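\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,latexsym,hyperref,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] {#1} \end{enumerate}}
\newcommand{\mh}{\mathbb}
\newcommand{\mr}{\mathrm}
\newcommand{\mc}{\mathcal}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bI}{\mathbf I}
\newcommand{\new}{\mathrm{new}}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Bounded cohomology of unitary representations]{Bounded cohomology of unitary
representations of $p$-adic groups of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E41, 22E50, 20E08, 11F70}

\begin{abstract}
Let $G$ be a semisimple group of rank one over a non-archimedean local field. We determine
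the Ext-groups over $L^1(G)$ from the trivial representation to a unitary representation $V$,
that is, the continuous bounded cohomology of $V$. In degree two it is an explicit Hilbert
space of newvectors. In degrees at least three it is either always zero or always
infinite dimensional. For irreducible $V$ the first case occurs precisely when the functionals
invariant under a minimal Levi subgroup form a finite dimensional space. For $PGL_2$ the
answer is given by the root number, which leads to an Eichler--Shimura isomorphism between
quasimorphisms and modular forms.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $G$ be a connected semisimple group over a non-archimedean local field $\mh F$, of any
characteristic. Extensions of $G$-representations can be formed over the Hecke algebra
$\mc H(G)$ or over one of its completions. Meyer \cite{Mey} and Schneider--Zink \cite{ScZi}
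showed that passing to the Schwartz algebra does not change the Ext-groups of admissible
tempered representations. Opdam and Solleveld \cite{OpSo} explained this by means of a
contraction of the Bruhat--Tits building that is supported in convex hulls.

Another natural completion is $L^1(G)$, over which every unitary representation $V$ is a module.
Its basic Ext-groups are the continuous bounded cohomology groups \cite{Joh,Mon1}:
\[
\mr{Ext}^n_{L^1(G)}(\C,V) = H^n_b(G,V).
\]
Their counterparts over $\mc H(G)$ are the groups $H^n(G,V)$, which Casselman \cite{Cas2}
computed for irreducible $V$. When $G$ is simple, only the trivial and the Steinberg
representation contribute. In this paper we solve the corresponding problem over $L^1(G)$
for all groups of rank one, all unitary representations and all degrees.

So suppose that the building of $G$ is a tree. Let $A$ be an apartment, $N$ its stabilizer and
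$\sgn : N \to \{\pm 1\}$ the orientation character of $A$. The kernel $M$ of $\sgn$ is a minimal
Levi subgroup. For a segment $J \subset A$ of length $|J| \geq 2$, let $V_J^\new$ be the space
of vectors that are invariant under the fixer of $J$ and orthogonal to the invariant vectors
of the fixers of all smaller segments. We prove that
\begin{equation}\label{eq:intro1}
H^2_b(G,V) \cong \Big\{ (u_J) \in \prod_J V_J^\new :
u_{nJ} = \sgn(n)\, n u_J \;\; \forall n \in N,\;
\sum_{J \bmod M} (|J|-1) \|u_J\|^2 < \infty \Big\}
\end{equation}
and that, for every $n \geq 3$,
\begin{equation}\label{eq:intro2}
\dim H^n_b(G,V) = \begin{cases}
0 & \text{if } V_J^\new = 0 \text{ for all sufficiently long } J, \\
\infty & \text{otherwise.}
\end{cases}
\end{equation}
For irreducible $V$ both statements can be expressed with periods of the smooth vectors:
\begin{equation}\label{eq:intro3}
\begin{aligned}
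& \dim H^1(G,V) + \dim H^2_b(G,V) = \dim \Hom_N(V^\infty,\sgn), \\
& H^n_b(G,V) = 0 \iff \dim \Hom_M(V^\infty,\C) < \infty \qquad (n \geq 3).
\end{aligned}
\end{equation}
Thus bounded cohomology is governed by harmonic analysis on $G/M$. Both cases of
\eqref{eq:intro2} occur among discrete series. The Steinberg representation of $PGL_2$ has no
bounded cohomology, while that of the quasi-split group $SU_3$ has infinite dimensional
bounded cohomology in every degree $n \geq 3$.

For $G = PGL_2(\mh F)$ and $V$ irreducible of infinite dimension, $H^n_b(G,V)$ vanishes unless
$n = 2$, and the remaining group is described by the root number:
\begin{equation}\label{eq:intro4}
\dim H^1(G,V) + \dim H^2_b(G,V) = \tfrac12 \big( 1 - \varepsilon(\tfrac12,V) \big).
\end{equation}
This has a global consequence. Let $\Gamma \subset PGL_2(\Q_p)$ be the lattice attached to a
maximal order in a definite quaternion algebra of discriminant $\Delta$. Classically
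$H^1(\Gamma,\C)$ is the space of weight two newforms of level $\Delta p$ with Atkin--Lehner
sign $-1$ at $p$. The levels $\Delta p^c$ with $c \geq 2$ turn out to account for the
Hecke-finite part of the second bounded cohomology:
\begin{equation}\label{eq:intro5}
H^2_b(\Gamma,\C)_{\mr{fin}} \cong
\bigoplus\nolimits_{c \geq 2} S_2^\new \big( \Gamma_0(\Delta p^c) \big)^{w_p = -1}.
\end{equation}

Let us compare this with earlier work. Burger and Monod \cite{BurMo2} computed the second
bounded cohomology of the irreducible unitary representations of $SL_2(\mh R)$. With trivial
coefficients, the bounded cohomology of $p$-adic groups vanishes by \cite{BucMo} in rank one and
by \cite{Mon3} in general. Closest to our results is the paper of Zhao \cite{Zha}, who treated all
degrees for the irreducible unitary representations of the full automorphism group of a regular
tree, using their classification. We need neither a classification nor irreducibility, and our
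arguments apply to that group as well. It was recently shown, by different means, that the real
bounded cohomology of free groups is infinite dimensional in all degrees $n \geq 2$ \cite{JDP}.
We do not solve the problem in higher rank, where it is known from \cite{Mon2} that for simple,
simply connected $G$ and $V^G = 0$ there is no bounded cohomology below twice the rank.

We start from the aligned complex of Bucher and Monod \cite{BucMo}, which reduces everything to
a coefficient system on $A$. The vectors fixed along the two kinds of half-lines in $A$ form two
filtrations, much like the incoming and outgoing subspaces of Lax and Phillips \cite{LaPh}.
Each filtration gives an acyclic complex, and the complement of their sum is spanned by
newvectors. This yields \eqref{eq:intro1}, with cocycles of the kind introduced by Brooks
\cite{Bro}, and the first case of \eqref{eq:intro2}. For the second case we show that the uniform
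boundary condition of \cite{MaMo} fails in every degree. The main tool is a suspension, which
raises the degree by one and turns positions on a line into length scales.

\section{The aligned complex}

Let $\mc G$ be a connected semisimple $\mh F$-group of $\mh F$-rank one and put
$G = \mc G(\mh F)$. Its building $\mc B$ is a locally finite tree in which every vertex has at
least three neighbours. The apartments are the bi-infinite geodesics. The action of $G$ is proper
and strongly transitive \cite{BrTi}:
\begin{equation}\label{eq:1.1}
\parbox{0.8\textwidth}{every isomorphism between two apartments that moves vertices over even
distances is induced by an element of $G$.}
\end{equation}
We identify the vertex set of one apartment $A$ with $\Z$, and we define $N$, $M$ and $\sgn$ as
in the introduction. The group $N$ contains the reflections in all vertices of $A$, and $M$ acts
by the translations over $d\Z$, where $d \in \{1,2\}$.

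Suppose that $g \in G$ maps a nonempty subset $x \subset A$ into $A$. Then $g|_x$ extends to an
isometry $\phi$ of $A$, and \eqref{eq:1.1} applies to $\phi g^{-1} : gA \to A$. Hence
\begin{equation}\label{eq:1.2}
g|_x = n|_x \quad \text{for some } n \in N.
\end{equation}

By an interval we mean a nonempty set of consecutive integers. The pointwise fixer $K_I$ of an
interval $I$ is compact. Let $V$ be a continuous unitary representation of $G$ on a separable
Hilbert space, and let $e_I$ be the orthogonal projection on $V_I := V^{K_I}$. We abbreviate
\[
V_a^+ = V_{[a,\infty)}, \qquad V_b^- = V_{(-\infty,b]}.
\]
The spaces $V_I$ increase with $I$, and those with $I$ finite span a dense subspace of $V_A$.

\begin{lem}\label{lem:1.1}
\enuma{
\item If $I \cap J$ contains an edge, then $e_I e_J = e_J e_I = e_{I \cap J}$.
\item $V_a^+ \cap V_b^- = V_{[a,b]}$ for all $a \leq b$.
\item There is a constant $C$ such that, for all $a \leq b$, every $v \in V_a^+ + V_b^-$ equals
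$v^+ - v^-$ with $v^+ \in V_a^+$, $v^- \in V_b^-$ and $\|v^\pm\| \leq C \|v\|$. In particular
$V_a^+ + V_b^-$ is closed.
\item $V^M = V^G$.
}
\end{lem}
\emph{Proof.}
(a) It suffices to show that $K_{I \cap J} = K_I K_J$. This is clear for nested intervals, so
we may assume that $I \cap J = [a,b]$, $I \subset (-\infty,b]$ and $J \subset [a,\infty)$.
For $g \in K_{[a,b]}$, consider the map $A \to \mc B$ which is the identity on $(-\infty,b]$ and
equals $g$ on $[a,\infty)$. Since $a < b$ it is locally injective, so it is an isomorphism onto
an apartment. By \eqref{eq:1.1} it is induced by some $k \in K_I$, and then $k^{-1} g \in K_J$.

(b) For $a < b$ this follows from (a). Consequently $V_a^+ \cap V_a^-$ is fixed by $K_{[a,a+1]}$
and by $K_{[a-1,a]}$. These two groups generate $K_{\{a\}}$, because $K_{\{a\}}$ acts doubly
transitively on the neighbours of $a$, of which there are at least three.

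(c) For $a < b$ the projections on $V_a^+$ and $V_b^-$ commute, so $C = 1$ works. For $a = b$ we
decompose orthogonally
\[
V_a^+ = V_{[a,a+1]} \oplus X, \qquad V_a^- = V_{[a-1,a]} \oplus Y.
\]
By (a), $X \perp V_a^-$ and $Y \perp V_a^+$. The selfadjoint operator
$e_{[a,a+1]} + e_{[a-1,a]}$ comes from the group algebra of a finite quotient of $K_{\{a\}}$, so
it has closed range. That range is dense in $V_{[a,a+1]} + V_{[a-1,a]}$, hence equal to it.
Thus $V_a^+ + V_a^-$ is closed, and the open mapping theorem provides a constant. It depends
only on the parity of $a$.

(d) Let $v \in V^M$. The number $\|e_{[a,\infty)} v\|$ does not change under $a \mapsto a-2$ and
it tends to $\|v\|$ as $a \to -\infty$. Hence $v \in V_a^+$ for all $a$, and likewise
$v \in V_a^-$. By (b), $v$ is fixed by $K_{\{0\}}$ and $K_{\{1\}}$. These generate the group of
elements that move vertices over even distances, and by \eqref{eq:1.1} that group generates $G$
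together with $M$. $\qquad \Box$ \\[2mm]

A coefficient system $\mc F$ on $A$ consists of Hilbert spaces $\mc F_I$ for the finite intervals
$I$, compatible contractive maps $\mc F_I \to \mc F_{I'}$ for $I \subset I'$, and a compatible
action of $N$ by unitaries $\mc F_I \to \mc F_{nI}$. For $x \in \Z^{n+1}$ let $[x]$ be the smallest
interval containing its entries. We denote by $C^n(\mc F)$ the Banach space of bounded,
alternating, $N$-equivariant functions $f$ on $\Z^{n+1}$ with $f(x) \in \mc F_{[x]}$. The
simplicial coboundary $\delta$ makes these into a complex, with cohomology $H^n(\mc F)$.

A tuple of vertices of $\mc B$ is called aligned if it lies on a geodesic. Part (a) of the
next result is due to Bucher and Monod \cite{BucMo}.

\begin{thm}\label{thm:1.2}
\enuma{
\item Let $E$ be the dual of a separable, continuous, isometric Banach representation of $G$.
Then $H^*_b(G,E)$ is naturally the cohomology of the complex of bounded, alternating,
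$G$-equivariant functions from aligned tuples to $E$.
\item $H^*_b(G,V)$ is the cohomology of the coefficient system $I \mapsto V_I$.
}
\end{thm}
\emph{Proof.}
(a) We include a short argument, with a contraction supported in hulls as in \cite{OpSo}.
Fix a vertex $x_0$. For an aligned simplex $\sigma$ let $m_\sigma$ be the point of its convex hull
closest to $x_0$, and put $Y_\sigma = \sigma \cup \{x_0,m_\sigma\}$. Then $Y_\tau \subset Y_\sigma$
for every face $\tau$ of $\sigma$, and the aligned subsets of $Y_\sigma$ form a cone with apex
$m_\sigma$. Therefore
\[
h(\emptyset) = x_0, \qquad h(\sigma) = m_\sigma * (\sigma - h \partial \sigma)
\]
defines a contraction of the augmented complex of aligned chains. It is $\ell^1$-bounded in each
degree and it commutes with the open subgroup $G_{x_0}$. Hence the bounded aligned cochains form
a strong resolution of $E$. They are relatively injective because $G$ acts properly, so their
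$G$-invariants compute $H^*_b(G,E)$ \cite[Theorems 4.5.2 and 7.2.1]{Mon1}.

(b) Every aligned tuple can be moved into $A$. By \eqref{eq:1.2}, restriction to $A$ identifies
the complex from (a) with the complex of $I \mapsto V_I$. $\qquad \Box$ \\[2mm]

We will compare this coefficient system with the constant systems $V_A$ and $V_A \otimes \sgn$,
and with $[a,b] \mapsto V_a^+ \oplus V_b^-$. In the latter the elements of $N \setminus M$
interchange the two summands.

\begin{lem}\label{lem:1.3}
These three systems have no cohomology in positive degrees. If $V^G = 0$, they have none in
degree zero either.
\end{lem}
\emph{Proof.}
The $N$-equivariant cochains form a direct summand of the $M$-equivariant ones, so we may work
with the latter and treat $V^+$ and $V^-$ separately. For a cochain $f$ of degree $n \geq 1$ with
values in $V_A$ or in $V^+$ we put
\[
(hf)(x_1,\ldots,x_n) = \underset{k \to \infty}{\mr{LIM}} \, f(kd,x_1,\ldots,x_n),
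\]
where LIM is a shift invariant Banach limit, taken weakly. For large $k$ the point $kd$ does not
affect the left end of $[x]$, so $hf$ has values in the same system. It is bounded and
$M$-equivariant, and $\delta h f + h \delta f = f$. For $V^-$ we let $k$ go to $-\infty$.
A $0$-cocycle is a constant in $V^M$, so the last claim follows from Lemma \ref{lem:1.1}.d.
$\qquad \Box$ \\[2mm]

In particular $H^n_b(G,V^G) = 0$ for $n > 0$, as was shown in \cite{BucMo}.

\section{Newvectors}

Let $\mc J$ be the set of finite intervals $J = [a,b]$ of length $|J| = b-a \geq 2$. For such
$J$ we write $J^\circ = [a+1,b-1]$ and
\[
V_J^\new = V_J \ominus \big( V_{[a+1,b]} + V_{[a,b-1]} \big).
\]
We say that $V$ has \emph{bounded conductor} if $V_J^\new = 0$ for all sufficiently long $J$.
For any finite interval we put
\[
Q_{[a,b]} = V_A \ominus (V_a^+ + V_b^-).
\]
These spaces decrease as the interval grows. With the orthogonal projections as transition
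maps, they form a coefficient system $Q$.

\begin{lem}\label{lem:2.1}
\enuma{
\item $V_J^\new$ is orthogonal to $V_I$ for every interval $I$ that does not contain $J$.
In particular the spaces $V_J^\new$ are mutually orthogonal.
\item $Q_I$ is the Hilbert direct sum of the $V_J^\new$ with $I \subset J^\circ$.
}
\end{lem}
\emph{Proof.}
(a) Let $J = [a,b]$ and $v \in V_J^\new$. Since $[a+1,b]$ contains an edge, Lemma \ref{lem:1.1}.a
gives $e_{[a+1,\infty)} v = e_{[a+1,b]} v = 0$. Similarly $e_{(-\infty,b-1]} v = 0$. An interval
which does not contain $J$ lies in one of these two half-lines.

(b) By (a) the sum is contained in $Q_I$. Let $v \in Q_I$ be orthogonal to it. We show by
induction on the length that $v \perp V_J$ for every finite interval $J$. Write $I = [a,b]$. If
$J \subset [a,\infty)$ or $J \subset (-\infty,b]$, this holds by the definition of $Q_I$.
Otherwise $J \in \mc J$ and $I \subset J^\circ$. Then $v$ is orthogonal to $V_J^\new$ by assumption
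and to the rest of $V_J$ by induction. As the $V_J$ span a dense subspace of $V_A$, we get
$v = 0$. $\qquad \Box$ \\[2mm]

Let $\mc D(V)$ be the Hilbert space on the right hand side of \eqref{eq:intro1}.

\begin{thm}\label{thm:2.2}
Let $V$ be a unitary representation of $G$.
\enuma{
\item $H^1_b(G,V) = 0$ and $H^{k+2}_b(G,V) \cong H^k(Q \otimes \sgn)$ for all $k \geq 0$,
naturally in $V$.
\item There is a natural isomorphism $\mc D(V) \to H^2_b(G,V)$. It sends $u$ to the class of
the cocycle
\[
c_u(x,y,z) = \sum_{J \subset [x,z],\; y \in J^\circ} u_J \qquad (x < y < z).
\]
\item If $V$ has bounded conductor, then $H^n_b(G,V) = 0$ for all $n \geq 3$.
}
\end{thm}
\emph{Proof.}
The summand $V^G$ contributes neither to $Q$ nor to bounded cohomology in positive degrees, so
we assume that $V^G = 0$.

(a) Put $S_{[a,b]} = V_a^+ + V_b^-$. By Lemma \ref{lem:1.1} there are exact sequences of
coefficient systems
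\begin{align*}
& 0 \to V_{[a,b]} \to V_a^+ \oplus V_b^- \to S_{[a,b]} \otimes \sgn \to 0, \\
& 0 \to S_{[a,b]} \otimes \sgn \to V_A \otimes \sgn \to Q_{[a,b]} \otimes \sgn \to 0,
\end{align*}
where the first is given by $v \mapsto (v,v)$ and $(v^+,v^-) \mapsto v^+ - v^-$. On each interval,
both surjections have a linear section with values in the orthogonal complement of the kernel.
These sections are $N$-equivariant and, by Lemma \ref{lem:1.1}.c, uniformly bounded. Applying them
pointwise, we see that both sequences induce short exact sequences of cochain complexes. The middle
complexes have no cohomology by Lemma \ref{lem:1.3}. Now the claim follows from the two long exact
sequences and Theorem \ref{thm:1.2}.b.

(b) By Lemma \ref{lem:2.1}, a $0$-cochain $f$ of $Q \otimes \sgn$ is a cocycle if and only if
the $J$-component $u_J$ of $f(x)$ is independent of $x \in J^\circ$. Equivariance says that
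$u_{nJ} = \sgn(n)\, n u_J$, and boundedness says that
\[
\sum\nolimits_{x=0}^{d-1} \|f(x)\|^2 = \sum\nolimits_{J \in \mc J / M} (|J|-1) \|u_J\|^2
\]
is finite. Thus $H^0(Q \otimes \sgn) = \mc D(V)$. To follow $u$ through the connecting maps,
regard $f$ as a function to $V_A$. For $x < y$ we have $f(y) - f(x) = f^+(x,y) - f^-(x,y)$ with
\[
f^+(x,y) = \sum_{x \leq a < y < b} u_{[a,b]} \in V_x^+, \qquad
f^-(x,y) = \sum_{a < x < b \leq y} u_{[a,b]} \in V_y^-.
\]
Finally $f^+(y,z) - f^+(x,z) + f^+(x,y) = c_u(x,y,z)$.

(c) Let $N_J$ be the stabilizer of $J$ in $N$. When $V$ has bounded conductor,
$C^*(Q \otimes \sgn)$ is a finite direct sum, over $J \in \mc J / N$, of the $N_J$-invariants in
the cochain complex of the full simplex on $J^\circ$ with coefficients in
$V_J^\new \otimes \sgn$. Here $N_J$ acts through a group of order at most two, so each summand
is exact in positive degrees. $\qquad \Box$

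\section{Filling constants}

In this section we prove a strong converse to Theorem \ref{thm:2.2}.c. Each summand in the proof
of that statement is exact, and we have to show that this exactness is not uniform. For a complex
$C$ of normed spaces, let $\phi_k(C)$ be the infimum of the numbers $R$ such that every coboundary
$f$ of degree $k$ equals $\delta b$ with $\|b\| \leq R \|f\|$.

We use two kinds of scalar $n$-cochains on a finite interval $I$. Alternating cochains are
alternating functions on $I^{n+1}$. Flag cochains are functions on the chains
$F_0 \subset \cdots \subset F_n$ of subintervals of $I$, with repetitions allowed. We call both
tuples and flags cells, and we agree that a cochain on $I$ has the value $0$ on cells which are not
contained in $I$. Coboundaries are always formed within $I$.

A \emph{family} $\bI$ is a finite or infinite collection of finite intervals $I_j$ of pairwise
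different lengths, together with labels $\eta_j \in \{1,-1,0\}$. Let $\rho_j$ be the reflection
of $I_j$. We denote by $\mc A(\bI)$ the complex of all $f = (f_j)$, where $f_j$ is an alternating
cochain on $I_j$, such that $f_j \circ \rho_j = \eta_j f_j$ whenever $\eta_j \neq 0$ and such that
\begin{equation}\label{eq:3.1}
\|f\|^2 := \sup_\sigma \sum\nolimits_j \sum\nolimits_{t \in \Z} |f_j(\sigma + t)|^2 < \infty.
\end{equation}
The supremum runs over all cells of the relevant dimension. With flag cochains we obtain in the
same way a complex $\mc A'(\bI)$. For a finite family both complexes are exact in positive degrees.

\begin{lem}\label{lem:3.1}
\enuma{
\item If $V$ does not have bounded conductor, then $C^*(Q \otimes \sgn)$ has a direct summand
isomorphic to $\mc A(\bI)$, for some infinite family $\bI$.
\item For $k \geq 1$ there is a constant $C_k$ such that
$\phi_k(\mc A'(\bI)) \leq C_k \big( 1 + \phi_k(\mc A(\bI)) \big)$ for every family $\bI$.
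}
\end{lem}
\emph{Proof.}
(a) Choose infinitely many $J_j \in \mc J$ of different lengths, and unit vectors
$v_j \in V_{J_j}^\new$ which are eigenvectors for $N_{J_j}$. By Lemma \ref{lem:2.1} the lines
$\C n v_j$ with $n \in N$ span an orthogonal direct summand of $Q \otimes \sgn$. A cochain $f$ of
this summand is determined by the functions $f_j(\sigma) = \langle f(\sigma),v_j \rangle$ on
$I_j = J_j^\circ$. If $N_{J_j}$ contains a reflection, equivariance amounts to a condition
$f_j \circ \rho_j = \eta_j f_j$ with $\eta_j = \pm 1$. Otherwise there is no condition and we
put $\eta_j = 0$. Moreover
\[
\sum_j \sum_{t \in 2\Z} |f_j(\sigma+t)|^2 \leq \|f(\sigma)\|^2 \leq
\sum_j \sum_{t \in \Z} \big( |f_j(\sigma+t)|^2 + |f_j(-\sigma+t)|^2 \big),
\]
so the supremum norm of $f$ is equivalent to \eqref{eq:3.1}.

(b) Consider the two corresponding augmented chain complexes on $\Z$. To a cell we attach the set
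$Y$ of its entries, respectively of the endpoints of its members. The simplices in $Y$ form a cone
with apex $\min Y$, and the flags with endpoints in $Y$ form a cone with apex $[\min Y,\max Y]$.
The method of acyclic carriers, carried out with these cones, gives chain maps in both directions.
They commute with translations and they send a cell to a chain carried by its set $Y$, of
$\ell^1$-norm bounded in terms of the dimension. By averaging we make them commute with reflections
as well. In the same way we get homotopies, with the same properties, from their composites to the
identity.

By Minkowski's inequality the transposed maps are bounded for \eqref{eq:3.1}, uniformly in $\bI$.
So $\mc A(\bI)$ and $\mc A'(\bI)$ are homotopy equivalent with bounds that depend only on the
degree. $\qquad \Box$ \\[2mm]

Our induction on the degree passes through a third complex $\mc O(m)$, which involves no
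translations. An element of degree $n \geq 0$ is a collection
$g = (g_{lj})_{1 \leq l \leq j \leq m}$, where $g_{lj}$ is an alternating $n$-cochain on $[l,j]$.
We augment it with collections of scalars in degree $-1$, regarded as functions on the empty
cell. The norm is
\[
\|g\|^2 = \sup_\sigma \sum\nolimits_{l \leq j} |g_{lj}(\sigma)|^2.
\]
This complex is finite dimensional and exact.

\begin{lem}\label{lem:3.2}
\enuma{
\item $\phi_0(\mc O(m)) \geq \sqrt m$.
\item Let $k \geq 1$ and let $\bI$ be a finite family with all labels zero. Then
$\phi_k(\mc A(\bI)) \leq \sup_m \phi_k(\mc O(m))$.
}
\end{lem}
\emph{Proof.}
(a) In degree $-1$ the map $\delta$ is injective. The element with $g_{ll} = 1$ and $g_{lj} = 0$
for $l < j$ has $\|g\| = \sqrt m$ and $\|\delta g\| = 1$.

(b) Suppose that the supremum $R$ is finite, and let $f$ be a $k$-cocycle in $\mc A(\bI)$. For a
finite interval $I$ put $g_I(\sigma) = f_j(\sigma+t)$ if $I = I_j - t$, and $g_I = 0$ if $I$ is
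not of this form. The $g_I$ with $I \subset [-m,m]$ form a cocycle of norm at most $\|f\|$ in a
copy of $\mc O(2m+1)$. Choose primitives of norm at most $R\|f\|$ and pass to a pointwise limit
along a sequence $m \to \infty$. We obtain cochains $b_I$ with
\[
\delta b_I = g_I \quad \text{and} \quad
\sup_\sigma \sum\nolimits_I |b_I(\sigma)|^2 \leq R^2 \|f\|^2.
\]
The set of all such $(b_I)$ is convex, compact for pointwise convergence and stable under
translations. Hence it contains a translation invariant element. The components of that element
at the intervals $I_j$ form a primitive of $f$ of norm at most $R\|f\|$. $\qquad \Box$ \\[2mm]

Now we come to the suspension. It realizes the index $(l,j)$ by a wave of period $L_l$ on the
interval $I_j$. The coboundary of such a wave is negligible on cells much shorter than $L_l$ and
zero on cells longer than $I_j$. In this way $[l,j]$ becomes a range of length scales.

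\begin{prop}\label{prop:3.3}
Let $k \geq 0$ and $m \geq 1$. Every infinite family has a finite subfamily $\bI$ with
\[
\phi_k(\mc O(m)) \leq 14 \, \phi_{k+1}(\mc A'(\bI)).
\]
\end{prop}
\emph{Proof.}
Fix $0 < \kappa \leq 1/3$ with $3 m \kappa \, \phi_k(\mc O(m)) \leq 1/2$. Starting from
$L_0 = c_0 = 1$, we choose alternately integers $L_j$ and members $I_j$ of the family, of
cardinality $c_j$, such that
\begin{equation}\label{eq:3.2}
L_{j-1} \mid L_j, \qquad L_j \geq 2\pi m c_{j-1}, \qquad c_j \geq L_j / \kappa^2
\qquad (1 \leq j \leq m).
\end{equation}
Let $\bI$ consist of $I_1,\ldots,I_m$ and put $\chi_l(t) = \exp(2\pi i t / L_l)$. The functions
$\chi_l$ and $\overline{\chi_l}$ with $1 \leq l \leq j$ are $2j$ different characters of
$\Z / L_j \Z$. We define the scale $s(F)$ of an interval $F$ with at most $c_m$ points as the
least $i \geq 1$ such that $F$ has at most $c_i$ points.

Let $g \in \mc O(m)$ be a $k$-cocycle. For a flag $F = (F_0,\ldots,F_{k+1})$ in $I_j$ we put
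\begin{align*}
a_{lj}(F) & = \big( \chi_l(\min F_1) - \chi_l(\min F_0) \big) \,
g_{lj} \big( l \vee s(F_1),\ldots,l \vee s(F_{k+1}) \big), \\
f'_j(F) & = c_j^{-1/2} \sum\nolimits_{l \leq j} a_{lj}(F),
\end{align*}
where $\vee$ denotes the maximum. Each $a_{lj}$ is the cup product of a coboundary with the
pullback of a cocycle, so $f'_j$ is a cocycle.

To estimate its norm we fix a flag $F$. Translation over $t$ multiplies the formula for
$a_{lj}(F)$ by $\chi_l(t)$. The $t$ with $F + t \subset I_j$ lie in an interval whose cardinality
is divisible by $L_j$ and at most $2c_j$. By the orthogonality of characters
\[
\sum\nolimits_j \sum\nolimits_t |f'_j(F+t)|^2 \leq
2 \sum\nolimits_{j \geq s(F_{k+1})} \sum\nolimits_{l \leq j} |a_{lj}(F)|^2.
\]
In the terms with $l \leq s(F_1)$ all the $g_{lj}$ are evaluated at the same tuple, so these terms
add up to at most $4\|g\|^2$. If $l > s(F_1)$, then $F_1$ has at most $c_{l-1}$ points and
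\eqref{eq:3.2} gives $|a_{lj}(F)| \leq \|g\| / m$. These terms add up to at most $\|g\|^2$. Hence
$\|f'\| \leq \sqrt{10}\,\|g\|$, and
\[
f_j = f'_j + \eta_j \, f'_j \circ \rho_j
\]
defines a cocycle $f \in \mc A'(\bI)$ with $\|f\| \leq 7\|g\|$. Write $f = \delta b$ with
$\|b\| \leq 7 \phi_{k+1}(\mc A'(\bI)) \|g\|$. It remains to find a primitive of $g$ of norm at
most $2\|b\|$.

Since $c_j \geq 9 L_j$, there is an interval $W_j$ with $W_j + [-L_j,L_j] \subset I_j$, whose
cardinality $w_j$ is divisible by $L_j$ and at least $c_j/2$. For any cochain $z \in \mc A'(\bI)$,
$l \leq j$ and a flag $F$ in $[-L_j,L_j]$ we define
\[
\hat z_{lj}(F) = c_j^{1/2} w_j^{-1} \sum\nolimits_{t \in W_j} z_j(F+t) \overline{\chi_l(t)}.
\]
This operation commutes with $\delta$, and by Bessel's inequality
\begin{equation}\label{eq:3.3}
\sum\nolimits_{l \leq j} |\hat z_{lj}(F)|^2 \leq 2 \sum\nolimits_t |z_j(F+t)|^2.
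\end{equation}
Let $y$ be uniformly distributed in $[0,L_m-1]$ and let $y_i \in [0,L_i-1]$ be its residue modulo
$L_i$. The random intervals $P_i = [-y_i, L_i-1-y_i]$ satisfy
$0 \in P_1 \subset \cdots \subset P_m$ and $s(P_i) = i$. For $z$ of degree $n+1$ we define
$\Omega z \in \mc O(m)$, of degree $n \geq -1$, as the expectation
\[
(\Omega z)_{lj}(i_0,\ldots,i_n) = \mh E \, \hat z_{lj}(\{0\},P_{i_0},\ldots,P_{i_n})
\qquad (l \leq i_0 < \cdots < i_n \leq j).
\]
By \eqref{eq:3.3} and convexity, $\|\Omega z\| \leq \sqrt 2 \, \|z\|$.

We apply this to $f$. As a function of $t$, the term $(f'_j \circ \rho_j)(F+t)$ is a linear
combination of the $\overline{\chi_l}$, so it does not contribute to $\hat f$. Therefore
\[
\hat f_{lj}(\{0\},P_{i_0},\ldots,P_{i_k}) =
\big( \chi_l(-y_{i_0}) - 1 \big) g_{lj}(i_0,\ldots,i_k).
\]
As $L_l$ divides $L_{i_0}$, we have $\mh E \, \chi_l(-y_{i_0}) = 0$ and $\Omega f = -g$.
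On the other hand we can expand $f = \delta b$, which gives
\begin{equation}\label{eq:3.4}
g = \delta \Omega b - r, \qquad \text{where} \quad
r_{lj}(i_0,\ldots,i_k) = \mh E \, \hat b_{lj}(P_{i_0},\ldots,P_{i_k}).
\end{equation}

Finally we show that $r$ is small. Put $x = y_{i_0}$. The flag
$F = (P_{i_0},\ldots,P_{i_k}) + x$ depends only on $y - x$, so it is independent of $x$.
The intervals $W_j$ and $W_j - x$ differ in at most $2L_j$ points. By the Cauchy--Schwarz
inequality and \eqref{eq:3.2}
\[
\big| \hat b_{lj}(F-x) - \overline{\chi_l(x)} \, \hat b_{lj}(F) \big| \leq
c_j^{1/2} w_j^{-1} (2L_j)^{1/2} \|b\| \leq 3\kappa \|b\|.
\]
By independence $\overline{\chi_l(x)} \, \hat b_{lj}(F)$ has expectation zero. Hence all values of
$r$ are bounded by $3\kappa\|b\|$, and $\|r\| \leq 3m\kappa\|b\|$. By \eqref{eq:3.4} $r$ is a
cocycle, so the choice of $\kappa$ provides $r'$ with $\delta r' = r$ and $\|r'\| \leq \|b\|/2$.
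Then $\Omega b - r'$ is a primitive of $g$ of norm at most $2\|b\|$. $\qquad \Box$

\begin{thm}\label{thm:3.4}
Let $V$ be a unitary representation of $G$ which does not have bounded conductor. Then
$H^n_b(G,V)$ is infinite dimensional for every $n \geq 3$.
\end{thm}
\emph{Proof.}
Suppose that $\sup_m \phi_k(\mc O(m)) = \infty$, as is the case for $k = 0$ by
Lemma \ref{lem:3.2}.a. By Proposition \ref{prop:3.3} and Lemma \ref{lem:3.1}.b,
\begin{equation}\label{eq:3.5}
\parbox{0.8\textwidth}{$\phi_{k+1}(\mc A(\bI'))$ is unbounded as $\bI'$ runs through the finite
subfamilies of any infinite family.}
\end{equation}
For a family with all labels zero, Lemma \ref{lem:3.2}.b turns this into
$\sup_m \phi_{k+1}(\mc O(m)) = \infty$. By induction \eqref{eq:3.5} holds for all $k \geq 0$.

Let $\bI$ be an infinite family. If $H^{k+1}(\mc A(\bI))$ were zero, then
$\phi_{k+1}(\mc A(\bI))$ would be finite by the open mapping theorem. This contradicts
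\eqref{eq:3.5}, because the projections $\mc A(\bI) \to \mc A(\bI')$ are contractive. So
$H^{k+1}(\mc A(\bI)) \neq 0$. A partition of $\bI$ into any finite number of infinite subfamilies
decomposes $\mc A(\bI)$ as a direct sum, so in fact $H^{k+1}(\mc A(\bI))$ has infinite dimension.
By Lemma \ref{lem:3.1}.a and Theorem \ref{thm:2.2}.a, the same holds for $H^{k+3}_b(G,V)$.
$\qquad \Box$

\section{Periods and root numbers}

In this section $V$ is irreducible and unitary. By \cite{Ber} the space $V^\infty$ of smooth
vectors is admissible. We count dimensions in $\Z_{\geq 0} \cup \{\infty\}$.

\begin{thm}\label{thm:4.1}
\enuma{
\item $\dim H^1(G,V) + \dim H^2_b(G,V) = \dim \Hom_N(V^\infty,\sgn)$.
\item If $\Hom_M(V^\infty,\C)$ has finite dimension, then $H^n_b(G,V) = 0$ for all $n \geq 3$.
Otherwise all these groups have infinite dimension.
}
\end{thm}
\emph{Proof.}
The functionals in question are invariant under the compact group $K_A$. They can therefore be
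regarded as functionals on $V^\infty \cap V_A$, which is the union of the $V_I$ with $I$ finite.
By Lemma \ref{lem:2.1}.a this space is the algebraic direct sum
\begin{equation}\label{eq:4.1}
V^{\mr{old}} \oplus \bigoplus\nolimits_{J \in \mc J} V_J^\new, \qquad \text{where} \quad
V^{\mr{old}} = \sum\nolimits_{a \in \Z} V_{[a,a+1]}.
\end{equation}

(a) The $(N,\sgn)$-equivariant functionals on $\bigoplus_J V_J^\new$ form the product, over
$J \in \mc J / N$, of the finite dimensional spaces $\Hom_{N_J}(V_J^\new,\sgn)$. By Theorem
\ref{thm:2.2}.b, $H^2_b(G,V)$ is a Hilbert direct sum of spaces of the same dimensions. So it
remains to compare $\Hom_N(V^{\mr{old}},\sgn)$ with $H^1(G,V)$.

By Lemma \ref{lem:1.1}.b, $V_{[a,a+1]}$ intersects $\sum_{a' < a} V_{[a',a'+1]}$ exactly in
$V_{\{a\}}$. Hence a functional on $V^{\mr{old}}$ is the same as a collection of functionals
$\lambda_a$ on the $V_{[a,a+1]}$, such that $\lambda_{a-1} = \lambda_a$ on $V_{\{a\}}$. A reflection
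in $a$ acts trivially on $V_{\{a\}}$. For an $(N,\sgn)$-equivariant collection the condition
therefore says that each $\lambda_a$ vanishes on $V_{\{a\}} + V_{\{a+1\}}$.

The group $H^1(G,V)$ is computed by the $G$-equivariant cellular cochains on the tree $\mc B$
\cite[Chapter X]{BoWa}. Representing $\lambda_a$ by a vector $f(a,a+1) \in V_{[a,a+1]}$, we
identify the above collections with the equivariant $1$-cochains that are orthogonal to all
coboundaries. These form a space isomorphic to $H^1(G,V)$.

(b) By admissibility $\Hom_M(V^{\mr{old}},\C)$ and all $V_J^\new$ have finite dimension. In view of
\eqref{eq:4.1}, $\Hom_M(V^\infty,\C)$ has finite dimension if and only if $V$ has bounded conductor.
Now apply Theorems \ref{thm:2.2}.c and \ref{thm:3.4}. $\qquad \Box$

\begin{cor}\label{cor:4.2}
Let $G = PGL_2(\mh F)$. Then $H^n_b(G,V) = 0$ for $n \notin \{0,2\}$. The space $H^2_b(G,V)$ has
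dimension one if $V$ is infinite dimensional, has conductor exponent $c \geq 2$ and has root number
$\varepsilon(\frac12,V) = -1$. In all other cases it is zero.
\end{cor}
\emph{Proof.}
A character has no newvectors, so let $V$ be infinite dimensional. Let $\varpi$ be a uniformizer.
For the standard apartment $K_{[0,n]}$ is the image of $\Gamma_0(\varpi^n)$, and the Atkin--Lehner
element $\big( \begin{smallmatrix} 0 & 1 \\ \varpi^n & 0 \end{smallmatrix} \big)$ reflects $[0,n]$.
By \cite{Cas1}, $V_{[0,n]}$ is zero for $n < c$ and a line for $n = c$, and for $n > c$ it is
spanned by the lines $V_J$ with $J \subset [0,n]$ and $|J| = c$. Hence $V_J^\new$ is a line if
$|J| = c \geq 2$, and is zero otherwise. By the local functional equation the Atkin--Lehner element
acts on $V_{[0,c]}$ by $\varepsilon(\frac12,V)$, see \cite[Theorem 3.2.2]{Sch}. Now the result
follows from Theorem \ref{thm:2.2}. $\qquad \Box$ \\[2mm]

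The only infinite dimensional $V$ with $c \leq 1$ and root number $-1$ is the Steinberg
representation, which is also the only one with $H^1(G,V) \neq 0$. This gives \eqref{eq:intro4}.

\begin{cor}\label{cor:4.3}
\enuma{
\item Suppose that $\mh F$ has characteristic zero and that $\mc G$ is the special orthogonal group
of a quadratic form of Witt index one. Then $H^2_b(G,V)$ has finite dimension and
$H^n_b(G,V) = 0$ for all $n \geq 3$.
\item Suppose that the relative root system of $\mc G$ is not reduced and that $V$ is the Steinberg
representation. Then $H^n_b(G,V)$ has infinite dimension for all $n \geq 3$.
}
\end{cor}
\emph{Proof.}
(a) Here $M$ has finite index in the fixed points of an involution of $G$, namely conjugation by
the isometry which is $-1$ on a hyperbolic plane and $1$ on its complement. By \cite{Del}
$\Hom_M(V^\infty,\C)$ has finite dimension, so Theorem \ref{thm:4.1} applies.

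(b) We have $V^\infty = C^\infty(\partial \mc B)/\C$. Suppose that $V$ has bounded conductor.
Then \eqref{eq:4.1} is finitely generated over the noetherian ring $\C[M/K_A]$. So is its
submodule $\bigoplus_{a \in \Z} C^\infty(X_a)^{K_A}$, where $X_a$ is the compact set of ends that
branch off from $A$ at $a$. It follows that $K_A$ has finitely many orbits in each $X_a$, and
these orbits are open.

The union of the $X_a$ can be identified with $U \setminus \{1\}$, where $U$ is the unipotent
radical of a minimal parabolic subgroup and $M$ acts by conjugation. The nontrivial elements of the
root subgroup for the divisible root form a nonempty $M$-stable subset without interior points.
This is a contradiction, so Theorem \ref{thm:3.4} applies. $\qquad \Box$

\section{Quasimorphisms and modular forms}

Let $D$ be a definite quaternion algebra over $\Q$, with discriminant $\Delta$ and maximal order
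$R$. For a prime $p \nmid \Delta$, the group $\Gamma = R[1/p]^\times / \Z[1/p]^\times$ is a cocompact
lattice in $G = PGL_2(\Q_p)$. It is virtually free, so $H^2_b(\Gamma,\C)$ is the space of
quasimorphisms of $\Gamma$ modulo homomorphisms and bounded functions. By strong approximation
\[
\Gamma \backslash G = D^\times \backslash (D \otimes \mh A_f)^\times \big/
\mh A_f^\times \prod\nolimits_{\ell \neq p} R_\ell^\times .
\]
Thus the Hecke operators $T_\ell$ with $\ell \nmid p\Delta$ act on functions on
$\Gamma \backslash G$ and commute with $G$. Via the induction isomorphism
$H^2_b(\Gamma,\C) \cong H^2_b(G,L^\infty(\Gamma \backslash G))$ from \cite[\S 10.1]{Mon1} they
act on $H^2_b(\Gamma,\C)$. Let $H^2_b(\Gamma,\C)_{\mr{fin}}$ be the sum of the finite dimensional
Hecke stable subspaces.

\begin{thm}\label{thm:5.1}
There is an isomorphism of Hecke modules
\[
H^2_b(\Gamma,\C)_{\mr{fin}} \cong
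\bigoplus\nolimits_{c \geq 2} S_2^\new \big( \Gamma_0(\Delta p^c) \big)^{w_p = -1}.
\]
\end{thm}
\emph{Proof.}
Put $V = L^2(\Gamma \backslash G)$. Burger and Monod \cite{BurMo1} proved that $L^2$-induction from
a lattice is injective in degree two. With Theorem \ref{thm:2.2}.b we get a Hecke equivariant
injection $H^2_b(\Gamma,\C) \to \mc D(V)$.

By the Jacquet--Langlands correspondence \cite{JaLa}, $V$ is the Hilbert direct sum of some
characters and of the local components $\pi_{f,p}$. Here $f$ runs once through the normalized
newforms of weight two for the groups $\Gamma_0(\Delta p^c)$ with $c \geq 0$. The operator $T_\ell$
acts on $\pi_{f,p}$ by $a_\ell(f)$, the conductor exponent of $\pi_{f,p}$ is $c$ and its root
number is $w_p(f)$. By the proof of Corollary \ref{cor:4.2}, $\mc D(V)$ is a Hilbert direct sum of
lines $\C u_f$, one for each $f$ with $c \geq 2$ and $w_p(f) = -1$. Different $f$ have different
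systems of eigenvalues, so the Hecke-finite vectors of $\mc D(V)$ are the finite linear
combinations of the $u_f$.

It remains to see that $u_f$ comes from $H^2_b(\Gamma,\C)$. The newvector of $\pi_{f,p}$ is a
continuous function on the compact space $\Gamma \backslash G$, and every value of the cocycle
$c_{u_f}$ is a sum of at most $c-1$ translates of it, up to sign. So this cocycle is bounded with
values in $L^\infty(\Gamma \backslash G)$, and by Theorem \ref{thm:1.2}.a it defines the required
class. $\qquad \Box$ \\[2mm]

The quasimorphism attached to $f$ is explicit. The newvector is a $\Gamma$-invariant function on
the oriented segments of length $c$ in $\mc B$, which changes sign when the orientation is reversed.
The quasimorphism sends $\gamma \in \Gamma$ to the sum of this function over all such segments in
the geodesic from a fixed vertex $x_0$ to $\gamma x_0$. For $c = 1$ the same formula gives the
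homomorphism attached to a harmonic cocycle.

\section{Generalization to non-algebraic groups}

The algebraic structure of $G$ was hardly used. Let now $G$ be any second countable, locally
compact group which acts continuously and properly on a locally finite tree, all of whose vertices
have at least three neighbours. Property \eqref{eq:1.1} says that the type preserving subgroup of
$G$ is strongly transitive, or equivalently that it is doubly transitive on the set of ends
\cite{CaCi}. Examples are the full automorphism groups of regular and biregular trees.

In Sections 1--3 we used only properness and \eqref{eq:1.1}. The proof of Theorem \ref{thm:4.1}
requires in addition that $V_I$ has finite dimension for every finite interval $I$. Therefore:

\begin{thm}\label{thm:6.1}
Suppose that $G$ satisfies \eqref{eq:1.1}. Then Theorems \ref{thm:2.2} and \ref{thm:3.4} hold for
all unitary representations of $G$, and Theorem \ref{thm:4.1} holds for the admissible ones.
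\end{thm}

\end{document}
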